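\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title{Reeb chords and Lagrangian Poincar\'e recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Arnold's chord conjecture is equivalent to Poincar\'e recurrence for
rational Lagrangians in the standard symplectic vector spaces. It is also equivalent
to its own special case for a single overtwisted contact structure on each sphere.
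As a consequence, the chord conjecture implies the Weinstein conjecture, and also the
nearby existence theorem in every exact or rational symplectic manifold. We do not
decide the chord conjecture itself. Finally, we prove that the Lagrangian Poincar\'e
recurrence conjecture of Ginzburg and Viterbo is false for monotone Lagrangians in
every dimension $2n\geq4$.
\end{abstract}

\section{Introduction}

Let $V$ be a manifold of odd dimension at least $3$ with a contact form $\alpha$. We
write $R_\alpha$ for the Reeb field and $\phi^\alpha_t$ for its flow. Legendrian and
Lagrangian submanifolds are always closed and non-empty.

\begin{defn}
A \textbf{chord} of a Legendrian $\Lambda\subseteq V$ is a pair
$(x,T)\in\Lambda\times(0,\infty)$ with $\phi^\alpha_T(x)\in\Lambda$. The
\textbf{chord conjecture} holds on a closed contact manifold if every Legendrian has a
chord for every contact form.
\end{defn}

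Arnold \cite{Arn} posed the conjecture for the standard $3$-sphere. It was proved by
Mohnke \cite{Moh} for boundaries of subcritical Stein domains, and by Hutchings and
Taubes \cite{HT} in dimension $3$. Recent work of Bro\'ci\'c and Cant \cite{BC}, Guo
and Zhou \cite{GZ} and Shelukhin \cite{She} covers certain cosphere bundles, Brieskorn
manifolds and many prequantization spaces.

The \textbf{Weinstein conjecture} asks for a closed Reeb orbit on every closed contact
manifold. It is known in dimension $3$ \cite{Tau}, and on overtwisted manifolds of all
dimensions \cite{Hof,AH,BEM}. One might hope that overtwisted manifolds are an
accessible case of the chord conjecture too. We will see that they are as hard as the
general case.

Now let $(X,\omega)$ be a symplectic manifold. Hamiltonian diffeomorphisms of $X$ are
always generated by compactly supported Hamiltonians.

\begin{defn}
A Lagrangian $L\subseteq X$ is \textbf{recurrent} under a Hamiltonian diffeomorphism
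$\varphi$ if $\varphi^k(L)\cap L\ne\emptyset$ for infinitely many $k\geq1$. It is
\textbf{wandering} if $\varphi^k(L)\cap L=\emptyset$ for all $k\geq1$.
\end{defn}

Ginzburg and Viterbo conjectured that every Lagrangian is recurrent. See
\cite{GG,PS} for the conjecture and for cases where it holds. Bro\'ci\'c and Shelukhin
\cite{BS} disproved it in dimensions at least $6$, and Schmitz \cite{Sch} did so in
dimension $4$. Their Lagrangians bound discs of incommensurable areas. This leaves the
question of what happens when the areas are commensurable.

\begin{defn}\label{def:rational}
A Lagrangian $L$ is \textbf{monotone} if the area is a positive multiple of the Maslov
index on $\pi_2(X,L)$. It is \textbf{rational} if there are $c>0$ and a principal
$\R/\Z$-bundle $\pi:P\to X$, with a connection form $A$ satisfying
$dA=c\,\pi^*\omega$, that has a horizontal section over $L$.
\end{defn}

A Lagrangian in the standard $\R^{2N}$ is rational exactly when the periods of
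$\lambda_{\mathrm{st}}=\sum p_j\,dq_j$ on it form a discrete group.

Let $\xi_{\mathrm{ot}}$ be the overtwisted contact structure on $S^{2N+1}$ that is
homotopic to the standard one as an almost contact structure. It exists and is unique
up to isotopy by \cite{BEM}. Here is the main theorem.

\begin{thm}\label{thm:main}
The following statements are equivalent.
\begin{enumerate}
\item The chord conjecture holds on every closed contact manifold.
\item The chord conjecture holds on $(S^{2N+1},\xi_{\mathrm{ot}})$ for infinitely many $N$.
\item In every symplectic manifold, every rational Lagrangian is recurrent under every
Hamiltonian diffeomorphism.
\item For infinitely many $N$, no rational Lagrangian in the standard $\R^{2N}$ is
wandering under the time-one map of a compactly supported autonomous Hamiltonian.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:consequences}
Each of the statements in Theorem \ref{thm:main} implies the following.
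\begin{enumerate}
\item The Weinstein conjecture holds on every closed contact manifold.
\item Let $H$ be a smooth function on a symplectic manifold $(X,\omega)$. Suppose that
$H^{-1}([-\varepsilon,\varepsilon])$ is compact, non-empty and free of critical points,
and that a positive multiple of $[\omega]$ is integral on $H^{-1}(0)$. Then some level
$H^{-1}(h)$ with $|h|<\varepsilon$ carries a periodic orbit.
\end{enumerate}
\end{thm}

The second conclusion is the nearby existence theorem, proved in $\R^{2n}$ by Hofer and
Zehnder \cite{HZ}. Its hypothesis holds whenever $\omega$ is exact. It cannot be
dropped, as Zehnder's irrational tori \cite{Zeh} show.

\begin{rem}
We neither prove nor disprove any of the four statements in Theorem \ref{thm:main}.
What the two theorems determine is how these conjectures depend on one another. We do
not know whether the Weinstein conjecture implies the chord conjecture.
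\end{rem}

\begin{cor}
Suppose that no rational Lagrangian in a standard symplectic ball has infinitely many
pairwise disjoint images under Hamiltonian diffeomorphisms of the ball. Then the chord
conjecture and the Weinstein conjecture hold in all dimensions.
\end{cor}

\begin{proof}
The iterates of a wandering Lagrangian are pairwise disjoint. They lie in any ball that
contains the Lagrangian and the support of the Hamiltonian. So statement 4.\ of Theorem
\ref{thm:main} holds.
\end{proof}

The monotone case of the recurrence conjecture can be decided outright. We are not
aware of an earlier monotone counterexample.

\begin{thm}\label{thm:monotone}
For each $n\geq2$ there are a linear symplectic form on $T^{2n}$ and a monotone
Lagrangian torus that is wandering under the time-one map of an autonomous Hamiltonian.
\end{thm}

We cut off Hamiltonians as in the work of Albers and Merry \cite{AM} on translated points. They
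lift a contact isotopy to the symplectization and show that the orbits relevant to the
problem stay in a compact set. The Hamiltonian can then be cut off without affecting
these orbits. We also cut off the ambient manifold. The following notion isolates what is needed.

\begin{defn}
A Legendrian $\Lambda$ in a possibly non-compact contact manifold $(V,\alpha)$ is
\textbf{confined} if there is a compact set $K\subseteq V$ such that $\phi^\alpha_t(x)$
is defined and lies in $K$ for all $x\in\Lambda$ and $t\geq0$.
\end{defn}

The chords of a confined Legendrian depend only on the germ of $\alpha$ along $K$. We
discard the rest of $V$ and transplant a stabilization of this germ, once into an
overtwisted sphere and once into $\R^{2N}$.

Closed Reeb orbits enter through the contact product, in which Sandon \cite{San}
describes the translated points of a contactomorphism as Reeb chords between its graph
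and the diagonal. We need only the case of the identity map.

\begin{lem}\label{lem:diagonal}
Let $(\Sigma,\alpha)$ be a closed contact manifold. Equip $\Sigma\times\Sigma\times\R$
with the contact form $\mathrm{pr}_2^*\alpha-e^u\,\mathrm{pr}_1^*\alpha$, where $u$ is
the coordinate on $\R$. Then $\Delta:=\{(x,x,0)\}$ is a confined Legendrian, and it has
a chord if and only if $R_\alpha$ has a closed orbit.
\end{lem}

\begin{proof}
The form vanishes on $\Delta$. Its Reeb flow is
$(x,y,u)\mapsto(x,\phi^\alpha_t(y),u)$, which preserves the compact set $\{u=0\}$.
\end{proof}

Several further ingredients are borrowed. The wandering Lagrangian in Proposition
\ref{prop:ball} is built from Mohnke's \cite{Moh}. Lemma \ref{lem:eight} is Gromov's
figure-eight construction \cite{Gro}. Lifting Legendrians to a bundle in order to
transfer the chord conjecture appears in \cite{BC}. The $h$-principle of \cite{BEM} was
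used to embed prescribed dynamics in Reeb flows in \cite{CMPP}. The flow in Theorem
\ref{thm:monotone} is of the kind considered by Zehnder \cite{Zeh}.

\section{Proofs}

Hamiltonian vector fields are defined by $i_{X_H}\omega=-dH$. The symplectization of
$(V,\alpha)$ is $(V\times\R^+,d(r\alpha))$, and the Hamiltonian vector field of $r$ is
$R_\alpha$. An almost contact structure on a manifold of dimension $2N+1$ is given by a
$1$-form $a$ and a $2$-form $\Omega$ with $a\wedge\Omega^N$ nowhere zero.

We use two results from the literature.

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.3]{BEM}}]\label{thm:BEM}
An almost contact structure that is a contact structure near a closed set $Z$ is
homotopic, relative to a neighborhood of $Z$, to a contact structure. On a closed
connected manifold, two overtwisted contact structures that are homotopic as almost
contact structures are isotopic.
\end{thm}

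\begin{thm}[\cite{Mul,Mur}]\label{thm:Muller}
There is a contact manifold whose symplectization contains a closed exact Lagrangian.
\end{thm}

The first step removes the characteristic classes of the contact structure.

\begin{lem}\label{lem:frames}
Suppose that some contact manifold contains a confined Legendrian without chords. Then
there is such a Legendrian in a contact manifold $(V_1,\alpha_1)$ for which
$\ker\alpha_1$ is a trivial symplectic vector bundle.
\end{lem}

\begin{proof}
Let $\Lambda\subseteq(V^{2n+1},\alpha)$ be confined to $K$ and have no chords. Choose a
compatible complex structure on $\xi=\ker\alpha$. Let $\pi:Q\to V$ be the bundle of
unitary frames of $\xi$, put $\mathfrak g:=\mathfrak u(n)$, and choose a connection form
$\theta\in\Omega^1(Q;\mathfrak g)$. On $Q\times\mathfrak g^*$ set
\[
\alpha_1:=\pi^*\alpha+\langle\mu,\theta\rangle,\qquad\mu\in\mathfrak g^*.
\]
Along $Q\times\{0\}$ we have
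\[
d\alpha_1=\pi^*d\alpha+\langle d\mu\wedge\theta\rangle,\qquad
\ker\alpha_1\cong\pi^*\xi\oplus(\mathfrak g\oplus\mathfrak g^*).
\]
Thus $\alpha_1$ is a contact form on a neighborhood $V_1$ of $Q\times\{0\}$, which we
choose to deformation retract onto $Q\times\{0\}$. The bundle $\pi^*\xi$ is
tautologically trivial, so $\ker\alpha_1$ is trivial.

The same formula shows that along $Q\times\{0\}$ the Reeb field of $\alpha_1$ is the
horizontal lift of $R_\alpha$. The submanifold
$\Lambda_1:=\pi^{-1}(\Lambda)\times\{0\}$ has dimension $n+n^2$ and $\alpha_1$ vanishes
on it, so it is Legendrian. It is confined to $K_1:=\pi^{-1}(K)\times\{0\}$. A chord of
$\Lambda_1$ would project to a chord of $\Lambda$.
\end{proof}

In the next two propositions $V_1,\alpha_1,\Lambda_1,K_1$ are as in Lemma
\ref{lem:frames}, and $\dim V_1=2m+1$.

\begin{prop}\label{prop:sphere}
Suppose that some contact manifold contains a confined Legendrian without chords. Then
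the chord conjecture fails on $(S^{2N+1},\xi_{\mathrm{ot}})$ for all large $N$.
\end{prop}

\begin{proof}
Fix $k\geq m+1$ and put $N:=m+k$. Define
\[
V_2:=V_1\times T^k\times(-1,1)^k,\qquad\alpha_2:=\alpha_1+\sum p_j\,dq_j,\]
where $q\in T^k=\R^k/\Z^k$ and $p\in(-1,1)^k$. The Reeb field of $\alpha_2$ is
$R_{\alpha_1}$. Hence $\Lambda_2:=\Lambda_1\times T^k\times\{0\}$ is a Legendrian without
chords, confined to $K_2:=K_1\times T^k\times\{0\}$.

We first embed $V_2$ in the sphere, matching the almost contact structures up to
homotopy. Choose a trivialization $TV_1\cong\R\oplus\C^m$ in which the pair
$(\alpha_1,d\alpha_1)$ is constant and standard. Since $2N+1\geq2\dim V_1+1$, there is a
proper embedding $e:V_1\to\R^{2N+1}=\R\oplus\C^N$. Its differential is a map from $V_1$
to the space of injective linear maps $\R^{2m+1}\to\R^{2N+1}$. This space is
$(2k-1)$-connected and $\dim V_1\leq2k-1$. So $de$ is homotopic to the constant
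inclusion.

Lifting the homotopy gives a map $G:V_1\to\mathrm{GL}(2N+1,\R)$ that is homotopic to the
constant identity and restricts to $de$ on $\R^{2m+1}$. The last $2k$ columns of $G$
frame the normal bundle of $e$. Let $E:V_1\times\C^k\to\R^{2N+1}$ be the corresponding
tubular neighborhood. Then $E$ pulls back the constant almost contact structure to one
that is homotopic to $(\alpha_1,d\alpha_1+\omega_{\C^k})$.

Compose $E$ with the symplectic embedding
\[
T^k\times(-1,1)^k\to\C^k,\qquad
(q,p)\mapsto\Big(\sqrt{(1+p_j)/\pi}\;e^{2\pi iq_j}\Big)_{j=1}^k,
\]
and identify $\R^{2N+1}$ with the complement of a point in $S^{2N+1}$, preserving
orientations. This gives an open embedding $\jmath:V_2\to S^{2N+1}$. On the contractible
set $\R^{2N+1}$ the standard almost contact structure of the sphere is homotopic to the
constant one. Its pullback by $\jmath$ is therefore homotopic to
$(\alpha_1,d\alpha_2)$. The pairs $(\alpha_1+s\sum p_j\,dq_j,d\alpha_2)$, $s\in[0,1]$,
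join this to $(\alpha_2,d\alpha_2)$.

Cut off the resulting homotopy outside a neighborhood of the compact set $\jmath(K_2)$.
We obtain an almost contact structure on $S^{2N+1}$ that is homotopic to the standard
one and is given by $\jmath_*\alpha_2$ near $\jmath(K_2)$. By a further homotopy in a
small ball disjoint from $\jmath(K_2)$, we make it a contact structure near an
overtwisted disc in that ball.

Theorem \ref{thm:BEM} now yields an overtwisted contact structure $\xi'$ that is
isotopic to $\xi_{\mathrm{ot}}$ and equals $\ker\jmath_*\alpha_2$ near $\jmath(K_2)$.
Using a partition of unity, choose a contact form for $\xi'$ that equals
$\jmath_*\alpha_2$ near $\jmath(K_2)$. Its forward Reeb orbits starting on
$\jmath(\Lambda_2)$ are those of $\jmath_*\alpha_2$, because the latter never leave
$\jmath(K_2)$. So $\jmath(\Lambda_2)$ has no chords.
\end{proof}

\begin{prop}\label{prop:ball}
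Suppose that some contact manifold contains a confined Legendrian without chords. Then
for all large $N$ there is a rational Lagrangian in $\R^{2N}$ that is wandering under the
time-one map of a compactly supported autonomous Hamiltonian.
\end{prop}

\begin{proof}
Let $W:=V_1\times\R^+$ and $\lambda:=r\alpha_1$. Then $TW$ is a trivial symplectic bundle
of rank $2d$, where $d:=m+1$. For any large $\ell$, choose an embedding $q:W\to\R^\ell$.
The forms $dq_j$ span $T^*W$, so $\lambda=\sum p_j\,dq_j$ for some smooth functions
$p_j$. Thus $(q,p):W\to\R^{2\ell}$ is an embedding that pulls back
$\lambda_{\mathrm{st}}$ to $\lambda$. Let $\nu$ be its symplectic normal bundle.

Put $N:=\ell+d$. The embedding $(q,p,0):W\to\R^{2N}$ has normal bundle
$\nu\oplus\C^d\cong\nu\oplus TW$, which is trivial. Let $W_0$ be a relatively compact
open neighborhood of $K_1\times[1,2]$. The symplectic neighborhood theorem gives a ball
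$B\subseteq\C^\ell$ about $0$ and a symplectic embedding
\[
E:W_0\times B\to\R^{2N}
\]
that extends $(q,p,0)$. If $\lambda_B$ is the standard primitive on $B$, then
$E^*\lambda_{\mathrm{st}}-\lambda-\lambda_B$ is closed and vanishes on
$W_0\times\{0\}$. Hence it is exact.

Since $\Lambda_1$ has no chords, the map
\[
\iota:\Lambda_1\times[0,\infty)\times\R^+\to W,\qquad
\iota(x,t,r):=(\phi_t^{\alpha_1}(x),r),
\]
is an injective immersion. It satisfies $\iota^*\lambda=r\,dt$. Choose $a>0$ so small
that $B$ contains the product $T_a$ of $\ell$ circles of area $a$, and that
$(0,1)\times(1,2)$ contains a circle $\gamma$ of area $a$. Then
\[
L:=E\big(\iota(\Lambda_1\times\gamma)\times T_a\big)
\]
is an embedded Lagrangian. The periods of $\lambda_{\mathrm{st}}$ on $L$ form the group
$a\Z$, so $L$ is rational.

Let $\chi$ be a compactly supported function on $W_0\times B$ that equals $1$ near
$K_1\times[1,2]\times T_a$. Transport the Hamiltonian $\chi r$ by $E$, extend it by
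zero, and let $\varphi$ be its time-one map. The forward orbits starting on $L$ never
see the cutoff, so
\[
\varphi^k(L)=E\big(\iota(\Lambda_1\times(\gamma+(k,0)))\times T_a\big).
\]
For $k\geq1$ this is disjoint from $L$, because $\iota$ is injective.
\end{proof}

To go in the opposite direction we must turn a rational Lagrangian into an exact one.
The next lemma supplies a substitute for the circle $\gamma$ that encloses no area.

\begin{lem}\label{lem:eight}
There are an exact symplectic manifold $(X_0,d\lambda_0)$ and a closed Lagrangian
\[
M_0\subseteq(0,1)\times\R^+\times X_0
\]
on which $r\,dt+\lambda_0$ is exact. Here $(t,r)$ are the coordinates on
$(0,1)\times\R^+$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:Muller} there is a symplectization $(X_0,d\lambda_0)$ containing a
closed Lagrangian $L_0$ with $\lambda_0|_{L_0}=dS$. Let $Z_u$ be the Liouville flow. Fix
$u_0>0$ with $Z_{u_0}(L_0)\cap L_0=\emptyset$. Choose a smooth function
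$u:\R/2\pi\Z\to\R$ that is supported in $(0,\pi)$ and equals $u_0$ near $\pi/2$. Put
\[
g(\vartheta):=-\frac{(e^{u})'(\vartheta)}{\sin\vartheta}.
\]
This function is smooth, and its support is a compact subset of
$(0,\pi)\setminus\{\pi/2\}$. For a constant $C>0$ define
\[
F:\R/2\pi\Z\times L_0\to\R^2\times X_0,\qquad
F(\vartheta,x):=\big(\cos\vartheta,\;C\sin2\vartheta+g(\vartheta)S(x),\;
Z_{u(\vartheta)}(x)\big).
\]
Write $(a,b)$ for the coordinates on $\R^2$. Since $\lambda_0$ vanishes on the Liouville
field,
\[
F^*(b\,da+\lambda_0)=-C\sin2\vartheta\,\sin\vartheta\,d\vartheta+d(e^uS).
\]
This form is exact.

The map $F$ is an immersion. Indeed, the first coordinate detects $\partial_\vartheta$
where $\sin\vartheta\ne0$, and the second does so near $\vartheta=0,\pi$, where $g$
vanishes. The third coordinate detects the directions along $L_0$.

A double point of $F$ must have the form $F(\vartheta,x)=F(-\vartheta,x')$ with
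$\vartheta\in(0,\pi)$. Then
\[
Z_{u(\vartheta)}(x)=x',\qquad2C\sin2\vartheta=-g(\vartheta)S(x).
\]
The first equation excludes $\vartheta=\pi/2$. The second then forces $\vartheta$ to lie
in the support of $g$. There $|\sin2\vartheta|$ is bounded away from zero, so the second
equation has no solution once $C$ is large. Thus $F$ is an embedding.

Finally, substitute $t=(a+2)/4$ and $r=4(b+b_0)$ with $b_0$ large. This moves the image
into $(0,1)\times\R^+\times X_0$, and $r\,dt-b\,da$ is exact.
\end{proof}

\begin{prop}\label{prop:converse}
Suppose that a rational Lagrangian $L\subseteq(X,\omega)$ is wandering under a
Hamiltonian diffeomorphism $\varphi$. Then some contact manifold contains a confined
Legendrian without chords.
\end{prop}

\begin{proof}
Rescale $\omega$ so that $c=1$ in Definition \ref{def:rational}, and let $s:L\to P$ be a
horizontal section. Generate $\varphi$ by a compactly supported $1$-periodic Hamiltonian
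$H_\tau$. After a reparametrization we may assume that $H_\tau=0$ for
$|\tau|\leq\frac14$.

With $X_0$ and $M_0$ as in Lemma \ref{lem:eight}, set
\[
W:=P\times\R^+\times X_0,\qquad\lambda:=rA+\lambda_0,
\]
\[
L':=\{(t\cdot s(x),r,y)\,:\,x\in L,\ (t,r,y)\in M_0\},
\]
where the dot denotes the action of $\R/\Z$. The map $(x,t)\mapsto t\cdot s(x)$ embeds
$L\times(0,1)$ in $P$ and pulls back $A$ to $dt$. So $L'\cong L\times M_0$ is an
embedded Lagrangian in $(W,d\lambda)$, and $\lambda|_{L'}=dS$ for some function $S$.

The Hamiltonian vector field of $r\,H_\tau\circ\pi$ is the horizontal lift of
$X_{H_\tau}$ plus $H_\tau R_A$. Its flow preserves $r$ and $y$ and covers the flow of
$H_\tau$. Choose a compactly supported function $\chi(r,y)$ that equals $1$ near the
projection of $M_0$ to $\R^+\times X_0$, and put
\[
H'_\tau:=\chi\,r\,H_\tau\circ\pi.
\]
This Hamiltonian has compact support, and the orbits starting on $L'$ never see the
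cutoff. If $\varphi'$ is its time-one map, then $\varphi'^{\,k}(L')$ projects to
$\varphi^k(L)$. Hence $L'$ is wandering under $\varphi'$.

On $W\times\R/\Z$ consider
\[
\alpha:=\lambda+(C-H'_\tau)\,d\tau.
\]
The kernel of $d\alpha$ is spanned by $\partial_\tau+X_{H'_\tau}$. On this vector field
$\alpha$ takes the value $C-H'_\tau+\lambda(X_{H'_\tau})$, which is positive for large
$C$. So $\alpha$ is a contact form, and $R_\alpha$ is a positive multiple of
$\partial_\tau+X_{H'_\tau}$. Take also $C>4\max|S|$. Then
\[
\Lambda:=\{(w,-S(w)/C)\,:\,w\in L'\}
\]
lies in the region $|\tau|<\frac14$, where $\alpha=\lambda+C\,d\tau$. It is therefore
Legendrian. It is confined to $(L'\cup\bigcup_\tau\operatorname{supp}H'_\tau)\times\R/\Z$,
up to taking the closure.

Lift a chord of $\Lambda$ to $W\times\R$. It runs from $(w,-S(w)/C)$ to
$(w',k-S(w')/C)$, where $w,w'\in L'$, $k\geq0$ is an integer and
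$w'=\varphi'^{\,k}(w)$. If $k=0$ then $w'=w$ and the chord has length zero, which is not
allowed. If $k\geq1$ then $L'$ is not wandering. So $\Lambda$ has no chords.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that each statement is equivalent to the following one.
\begin{equation}\label{eq:star}
\text{Every confined Legendrian, in every contact manifold, has a chord.}
\end{equation}

(1.) and (2.) In a closed contact manifold every Legendrian is confined. So
\eqref{eq:star} implies statement 1., which contains statement 2. By Proposition
\ref{prop:sphere}, statement 2.\ implies \eqref{eq:star}.

(3.) and (4.) Suppose that a rational Lagrangian is not recurrent under $\varphi$. Then
it is wandering under a sufficiently high power of $\varphi$, and \eqref{eq:star} fails
by Proposition \ref{prop:converse}. So \eqref{eq:star} implies statement 3., which
contains statement 4. By Proposition \ref{prop:ball}, statement 4.\ implies
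\eqref{eq:star}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:consequences}]
(1.) Apply \eqref{eq:star} to the Legendrian of Lemma \ref{lem:diagonal}.

(2.) Suppose that no level $H^{-1}(h)$ with $|h|<\varepsilon$ carries a periodic orbit.
We construct a wandering rational Lagrangian, contradicting statement 3.\ of Theorem
\ref{thm:main}.

Replace $X$ by $H^{-1}((-\varepsilon,\varepsilon))$ and put $Y:=H^{-1}(0)$. Choose a
diffeomorphism $Y\times(-\varepsilon,\varepsilon)\to X$, $(y,h)\mapsto y_h$, with
$H(y_h)=h$. After rescaling $\omega$, there is a circle bundle $P\to X$ with a
connection $A$ of curvature $\omega$. The quotient of $P\times P$ by the diagonal circle
is a circle bundle over $X\times X$. It carries the connection
$\mathrm{pr}_1^*A-\mathrm{pr}_2^*A$, whose curvature is
$\Omega:=\mathrm{pr}_1^*\omega-\mathrm{pr}_2^*\omega$.

Let $\psi_t$ be the flow of $H$, and define
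\[
\iota:Y\times\R\times(-\varepsilon,\varepsilon)\to X\times X,\qquad
\iota(y,t,h):=(\psi_t(y_h),y_h).
\]
This is an immersion because $X_H\neq0$, and it is injective because there are no
periodic orbits. The map $(x,t)\mapsto\psi_t(x)$ pulls back $\omega$ to
$\omega+dH\wedge dt$. Hence $\iota^*\Omega=dh\wedge dt$.

Choose $T$ so large that $(0,T)\times(-\varepsilon/2,\varepsilon/2)$ contains a simple
closed curve $\gamma$ enclosing area $1$. Then $L:=\iota(Y\times\gamma)$ is Lagrangian,
so the connection is flat over $L$. We check that its holonomy is trivial.

The loop $\iota(\{y\}\times\gamma)$ bounds a disc of area $\pm1$, so its holonomy
vanishes in $\R/\Z$. For a loop $\sigma$ in $Y$, the holonomy along
$\iota(\sigma\times\{(t,h)\})$ is the difference of the holonomies of $A$ along
$\psi_t(\sigma_h)$ and along $\sigma_h$. Up to sign, this is the area of the cylinder
swept out by $\sigma_h$. That area is zero, since $\sigma_h$ lies in a level of $H$.
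These loops generate the fundamental group of each component of $L$. Thus $L$ is
rational.

Let $\chi$ be compactly supported in $(-\varepsilon,\varepsilon)$ and equal to $1$ near
$[-\varepsilon/2,\varepsilon/2]$. Let $\varphi$ be the time-one map of the compactly
supported Hamiltonian
\[
(x_1,x_2)\mapsto T\,H(x_1)\,\chi(H(x_1))\,\chi(H(x_2)).
\]
Then $\varphi^k(L)=\iota(Y\times(\gamma+(kT,0)))$, which is disjoint from $L$ for every
$k\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
We begin with $n=2$. Choose $\beta,\delta\in\R$ such that $1,\beta,\delta$ are linearly
independent over $\mathbb Q$. Equip $T^4=\R^4/\Z^4$ with the symplectic form
\[
\omega:=dx_1\wedge(dx_2+\beta\,dx_3+\delta\,dx_4)+dx_3\wedge dx_4.
\]
The map
\[
\iota:\R/\Z\times\R^2\to T^4,\qquad
\iota(\vartheta,a,b):=(\vartheta,-\beta a-\delta b,a,b),
\]
is an immersion with $\iota^*\omega=da\wedge db$. It is injective. Indeed, if two points
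have the same image, then their $(a,b)$-coordinates differ by some $(i,j)\in\Z^2$ with
$\beta i+\delta j\in\Z$, and so $i=j=0$.

Let $\gamma\subseteq\R^2$ be the circle of radius $\frac18$ about the origin. Then
$L:=\iota(\R/\Z\times\gamma)$ is an embedded Lagrangian torus. Since $\pi_2(T^4)=0$, the
group $\pi_2(T^4,L)$ is the kernel of $\pi_1(L)\to\pi_1(T^4)$. It is infinite cyclic,
generated by the image of the disc that $\{0\}\times\gamma$ bounds. In the linear
Darboux coordinates $(x_1,\,x_2+\beta x_3+\delta x_4,\,x_3,\,x_4)$ on the universal
cover, $L$ lifts to the product of a line and a round circle. So this disc has Maslov
index $2$ and area $\pi/64$, and $L$ is monotone.

Let $H$ be a smooth function of $x_4\in\R/\Z$ that equals $-x_4$ for
$|x_4|\leq\frac14$. In this region $X_H=\partial_{x_3}-\beta\,\partial_{x_2}$. The
time-one map $\varphi$ therefore satisfies
\[
\varphi^k(L)=\iota\big(\R/\Z\times(\gamma+(k,0))\big).
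\]
As $\iota$ is injective, $L$ is wandering.

For $n>2$, take the product with the standard $T^{2n-4}$, multiply $L$ by a linear
Lagrangian subtorus, and keep the same function $H$. This changes neither
$\pi_2(X,L)$ nor the area and Maslov index of its generator.
\end{proof}

\end{document}
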